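\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\zfcm{{\mathsf{ZFC}^-}}
\newcommand\ck{{\omega_1^{\mathrm{CK}}}}
\newcommand\KO{{\mathcal{O}}}
\newcommand\cat{{}^\frown}
\newcommand\res{{\upharpoonright}}
\newcommand\Gen{\mathrm{Gen}}

\begin{document}
\title{Upper Bounds of Hyperdegrees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{03D30, 03D60 (Primary); 03C62, 03D55.}

\begin{abstract}
Answering a question of Sacks, we show that there is an increasing sequence of hyperdegrees with no minimal upper bound. Such a sequence exists below the hyperdegree of Kleene's $\KO$, and there are examples above every hyperdegree.

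The proof compares two nonstandard models of set theory along a recursive ordering whose wellfounded part measures the standard part of both. Information is carried from one model to the other by a strengthening of Harrington's jump inversion theorem for trees.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Given reals $x$ and $y$, write $x\leq_h y$ if $x$ is $\Delta^1_1$ in $y$. Equivalently, $x\in L_{\omega_1^y}[y]$, where $\omega_1^y$ is the supremum of the lengths of the $y$-recursive wellorderings. The degrees induced by $\leq_h$ are the \emph{hyperdegrees} (see e.g., Sacks \cite{Sa90} or Chong and Yu \cite{ChYu15}). Many constructions in the Turing degrees can be repeated for hyperdegrees, provided one keeps control of the ordinal $\omega_1^y$ of the real being built. This article concerns a classical construction for which that control cannot be had.

\begin{definition}
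A real $g$ is an \emph{upper bound} of a set of reals $I$ if $x\leq_h g$ for all $x\in I$. It is a \emph{minimal upper bound} if, in addition, no $v<_h g$ is an upper bound of $I$.
\end{definition}

Sacks \cite{Sa63} showed that every countable set of Turing degrees has a minimal upper bound, and Gandy and Sacks \cite{GaSa67} used perfect trees to produce a minimal hyperdegree. Later, Sacks \cite{Sa76} proved that the hyperdegrees in a countable admissible set have a minimal upper bound whenever the set satisfies $\Sigma_1$-dependent choice. Abramson \cite{Ab79} then found a countable admissible set over which perfect set forcing yields a non-minimal upper bound. His result limits the method, but does not exclude minimal upper bounds obtained by other means.

Sacks' \emph{minimal upper bound problem} (see \cite{Sa76,Sa90}) asks whether every countable set of hyperdegrees has a minimal upper bound. As far as we know, it has remained open. We show that the answer is negative:

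\begin{theorem}\label{ThmMain}
There is a sequence $x_0<_h x_1<_h\cdots<_h\KO$ with no minimal upper bound.
\end{theorem}

Call a real $x$ \emph{hyperlow} if $\omega_1^x=\ck$. We deduce Theorem \ref{ThmMain} from a stronger statement, according to which every upper bound lies far above some other one:

\begin{theorem}\label{ThmStrong}
There is a sequence $x_0\leq_T x_1\leq_T\cdots$ with a hyperlow upper bound $z\leq_T\KO$ and with the following property. For every upper bound $g$, there are an upper bound $v$ and a real $h\leq_h g$ such that every real hyperarithmetic in $v$ is recursive in $h$.
\end{theorem}

The phenomenon is not special to $\ck$:

\begin{theorem}\label{ThmRel}
For every real $x$, there is a sequence $x\leq_h x_0<_h x_1<_h\cdots$ with no minimal upper bound and with $\omega_1^{x_n}=\omega_1^x$ for all $n$.
\end{theorem}

Our starting point is the method by which Aguilera \cite{Ag19} compares patterns of $\Sigma^1_1$- and $\Pi^1_1$-reflection. If the $\alpha$-recursive wellorderings are cofinal in the next admissible ordinal (i.e., if $\alpha$ is \emph{Gandy}), then they measure the standard part of an illfounded model of that height. One obtains true statements by taking the model's least ordinal with some property and deciding whether it is standard. We use this idea at $\alpha=\omega$, with two models in place of one. The sequence is built from reals of a model $M$, an alleged minimal upper bound $g$ is placed in a model $N$, and a single recursive ordering measures both. We arrange for a certain family of $N$-least ordinals to be standard. The family is then bounded in $\ck$, and the bound forces $g$ to compute too much.

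The difficulty is that $M$ and $N$ need not agree on any nonstandard iterate of the Turing jump. We overcome it by putting into the sequence some reals which certify facts about these iterates to any model containing them, while revealing very little. They are obtained in Section \ref{SectInv} by adapting a construction of Harrington \cite{Ha76} (see Gerdes \cite{Ge10} and Simpson \cite{Si16}). The sequence is defined in Section \ref{SectChain}, and its upper bounds are analyzed in Section \ref{SectBounds}.

\medskip
\noindent\textbf{Convention.} ``Generic'' always means $1$-generic. A reduction or construction is \emph{uniform} if its index is given by a fixed partial recursive function of the indices and notations involved, independently of the oracles. $\zfcm$ is $\mathsf{ZFC}$, formulated with collection, without the power set axiom.

\section{Nonstandard Models and Generic Reals}\label{SectModels}
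By Harrison \cite{Ha68}, there is a recursive linear ordering $H$ of $\omega$ whose wellfounded part $W$ has length $\ck$. Fix one. Note that $H\setminus W$ is nonempty and has no least element.

Let $\Lambda=\omega^H$ be the set of formal sums $\omega^{e_1}+\dots+\omega^{e_n}$, where $e_1\geq\dots\geq e_n$ in $H$, with the usual ordering and addition. These are recursive, as are the set of limits and the predecessor function. Elements of the wellfounded parts of $H$ and $\Lambda$ are called \emph{wellfounded}. When working with a model, we call an element \emph{standard} if it really is wellfounded. If $e\in H$ is wellfounded, so is every $\omega^e\cdot n$.

For wellfounded $a\in\Lambda$, define $X^{(a)}$ by $X^{(0)}=X$, $X^{(a+1)}=(X^{(a)})'$, and $X^{(a)}=\bigoplus_{d<a}X^{(d)}$ at limits. Effective transfinite recursion gives the usual uniform reductions:
\[X^{(a)}\leq_T X^{(b)}\ \text{ if } a\leq b;\qquad X^{(a)}\leq_T Y^{(a)}\ \text{ if } X\leq_T Y;\qquad (X^{(a)})^{(b)}\equiv_T X^{(a+b)}.\]

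We shall use the following theorems of Kleene, Spector, and Gandy, all of which can be found in \cite{Sa90}.
\begin{enumerate}
\item[(H1)] If $g$ is hyperlow, then $x\leq_h g$ if, and only if, $x\leq_T g^{(a)}$ for some standard $a$.
\item[(H2)] Every wellordering of a subset of $\omega$ which is hyperarithmetic in $z$ has length less than $\omega_1^z$. A real $g$ fails to be hyperlow if, and only if, $\KO\leq_h g$.
\item[(H3)] Every nonempty $\Sigma^1_1(g)$ set has an element $z\leq_T\KO^g$ with $\omega_1^{z\oplus g}=\omega_1^g$.
\end{enumerate}

\begin{lemma}\label{LemModels}
Suppose $g$ is hyperlow. Then there are an $\omega$-model $N$ of $\zfcm$ containing $g$ and a hyperlow $z\leq_T\KO^g$ such that every real of $N$ is hyperarithmetic in $z$. Moreover,
\begin{enumerate}
\item\label{Mod1} $N$ computes $X^{(a)}$ correctly whenever $X\in N$ and $a$ is standard, and $N$ contains every real hyperarithmetic in $g$;
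\item\label{Mod2} some nonstandard $e\in H$ is wellfounded in the sense of $N$;
\item\label{Mod3} every subset of $W$ which belongs to $N$ is bounded in $W$.
\end{enumerate}
\end{lemma}
\begin{proof}
The codes of countable $\omega$-models of $\zfcm$ containing $g$ form a $\Sigma^1_1(g)$ set. It is nonempty, since $H(\omega_1)\models\zfcm$, so (H3) provides $z$ and $N$. The first part of \eqref{Mod1} is proved by induction on $a$, and the second follows from (H1).

By (H2), $W\notin N$. The wellfounded part of $H$ as computed in $N$ belongs to $N$ and includes $W$, so it is strictly larger than $W$. This gives \eqref{Mod2}. Finally, the downward closure of an unbounded subset of $W$ is $W$ itself, which gives \eqref{Mod3}.
\end{proof}

The remaining results of this section, and all those of Section \ref{SectInv}, are theorems of $\zfcm$. They will be applied within models as above.

\begin{lemma}\label{LemIterate}
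Suppose $b$ is wellfounded and $(y\oplus X^{(d)})'\leq_T y\oplus X^{(d+1)}$ uniformly for $d<b$. Then $(X\oplus y)^{(d)}\equiv_T y\oplus X^{(d)}$ for all $d\leq b$.
\end{lemma}
\begin{proof}
The reductions from left to right are defined by effective transfinite recursion. At a successor, take the jump of the preceding reduction and compose it with the one in the hypothesis. At a limit, join the preceding reductions. The other direction is immediate.
\end{proof}

Recall that $A\in2^\omega$ is \emph{generic over $Y$} if, for every $Y$-r.e.\ set $V$ of binary strings, some initial segment of $A$ either lies in $V$ or has no extension in $V$. We use the same terminology for binary functions on any infinite recursive set. We need some well-known facts; for (G3), see Yu \cite{Yu06}.
\begin{enumerate}
\item[(G1)] There is a real $\Gen(Y)$ which is generic over $Y$ and uniformly recursive in $Y'$. If $A$ is generic over $Y$, then $(A\oplus Y)'\leq_T A\oplus Y'$ uniformly.
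\item[(G2)] Genericity over $Y$ implies genericity over every $Y_0\leq_T Y$. It is preserved by restricting to an infinite recursive set and by adding a $Y$-recursive function modulo $2$.
\item[(G3)] $A\oplus B$ is generic over $Y$ if, and only if, $A$ is generic over $Y$ and $B$ is generic over $Y\oplus A$.
\end{enumerate}
By (G1), (G2), and Lemma \ref{LemIterate},
\begin{equation}\label{EqGeneric}
\text{if $w$ is generic over $X^{(b)}$, then $(X\oplus w)^{(d)}\equiv_T w\oplus X^{(d)}$ for all $d\leq b$.}
\end{equation}

The next lemma is an effective form of a familiar way of bounding a chain of Cohen extensions (cf.\ Hamkins \cite{Ham16}). We write $A=^*B$ if $A$ and $B$ differ at finitely many places.

\begin{lemma}\label{LemVariants}
Suppose that $u_0\oplus\dots\oplus u_n$ is generic over $Y$ for each $n$. Then there are $w_n=^*u_n$ such that $w=\bigoplus_n w_n$ is generic over $Y$ and recursive in $Y'\oplus\bigoplus_n u_n$.
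\end{lemma}
\begin{proof}
A condition is a finite partial function from $\omega\times\omega$ to $2$. At step $k$, we are given the columns $w_0,\dots,w_{k-1}$ and a condition $p_k$ on the other columns; initially, $p_0=\varnothing$. Let $V$ be the $k$th $Y$-r.e.\ set of conditions closed under extension. Let $V^*$ be the set of conditions $q$ on the first $k$ columns such that $q\cup p\in V$ for some $p\supseteq p_k$ on the other columns.

By (G2), $w_0\oplus\dots\oplus w_{k-1}$ is generic over $Y$. Hence it extends some $q$ which lies in $V^*$ or has no extension in $V^*$, and our oracle can find one. (If $k=0$, take $q=\varnothing$.) In the first case, choose $p$ as in the definition of $V^*$; in the second, let $p=p_k$. Then $q\cup p$ lies in $V$ or has no extension in $V$. Obtain $w_k$ by overwriting $u_k$ with the $k$th column of $p$, and let $p_{k+1}$ be the rest of $p$.
\end{proof}

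\section{Jump Inversion Theorems}\label{SectInv}
Harrington showed how to replace a tree recursive in $X^{(b)}$ by one recursive in $X$ whose paths have the least possible jumps. We need a version in which the paths also preserve the genericity of a prescribed real at each level.

A \emph{tree} is a nonempty subset of $\omega^{<\omega}$ closed under initial segments, and $[T]$ is its set of paths. We regard every r.e.\ index as an index of the tree it generates. A \emph{tree map} from $S$ to $T$ is a function $F$ from a subtree of $S$ into $T$ such that $F(\varnothing)=\varnothing$ and such that $\sigma\subsetneq\sigma'$ implies $F(\sigma)\subsetneq F(\sigma')$. For $f\in[\mathrm{dom}\,F]$, we put $F(f)=\bigcup_nF(f\res n)$.

\begin{definition}
A pair $(T,F)$ is a \emph{$Z$-copy} of $S$ if $F$ is a partial $Z$-recursive tree map from $S$ to $T$ and every $y\in[T]$ is of the form $F(f)$, where $f$ can be computed uniformly from $y\oplus Z$. The copy is \emph{full} if $\mathrm{dom}\,F=S$.
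\end{definition}

For $y$ and $f$ as in the definition, we have $y\oplus Z\equiv_T f\oplus Z$. We first invert one jump. The use of the recursion theorem below is akin to Robinson's guessing method for low sets \cite{Ro71}.

\begin{lemma}\label{LemOneStep}
Suppose $\Gamma\in2^\omega$ is recursive in $Y'$ and $S$ is a $Y'$-r.e.\ tree. One can uniformly find a $Y'$-copy $(T,F)$ of $S$ such that $T$ is recursive in $Y$ and
\begin{enumerate}
\item\label{One1} for every $y\in[T]$, $\Gamma$ is generic over $y\oplus Y$, and $(y\oplus Y)'\leq_T y\oplus Y'$ uniformly;
\item\label{One2} if $\Gamma$ is generic over $Y$, then the copy is full.
\end{enumerate}
\end{lemma}
\begin{proof}
We shall define a $Y'$-r.e.\ set $A$ of tuples. By the recursion theorem, we may use an index for it in advance. A \emph{witness} for a tuple $t$ is the code of the $Y'$-computation accepting $t$, together with the halting $Y$-computations that confirm its positive oracle answers. Thus $t$ has exactly one witness if $t\in A$, and none otherwise.

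Being a witness is $\Pi^0_1(Y)$. Say that $m$ is \emph{$n$-plausible} for $t$ if the claim that $m$ is a witness for $t$ is not refuted within $n$ steps. This relation is recursive in $Y$, whatever the index of $A$ may be.

For strings $\sigma$ and $\rho$, we define a set $T(\sigma,\rho)$ of strings extending $\rho$. It consists of $\rho$ and the elements of the following sets, where $i\in\omega$, $k=|\sigma|$, and triples in angle brackets are coded as single entries:
\begin{itemize}
\item $\tau\in D(\sigma\cat i,\rho)$ if, for some $m$ which is $|\tau|$-plausible for $(\sigma\cat i,\rho)$,
\[\tau\in T\big(\sigma\cat i,\ \rho\cat\langle0,i,m\rangle\big);\]
\item $\tau\in R(\sigma\cat i,\rho)$ if, for some $\nu\in D(\sigma\cat i,\rho)$ and some $m$ which is $|\tau|$-plausible for $(\sigma\cat i,\rho,\nu)$,
\[\tau\in T\big(\sigma\cat i,\ \nu\cat\langle1,k,m\rangle\big).\]
\end{itemize}
This is a recursion on $|\tau|-|\rho|$ in which $i$, $m$, and $\nu$ are read off from $\tau$, so all these sets are uniformly recursive in $Y$. Induction on $|\tau|-|\rho|$ shows two things about a string $\tau\in T(\sigma,\rho)$. First, all its initial segments extending $\rho$ belong to $T(\sigma,\rho)$. Second, it has no entry $\langle1,k',m\rangle$ with $k'<k$ after $\rho$. It follows that, after $\rho$, strings in $D(\sigma\cat i,\rho)$ have no entry of the form $\langle1,k,m\rangle$, while strings in $R(\sigma\cat i,\rho)$ have exactly one. Let $T=T(\varnothing,\varnothing)$.

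We now define $A$. Let $U_0,U_1,\dots$ list the $Y$-r.e.\ subsets of $\omega^{<\omega}\times2^{<\omega}$ which are closed under extension in both coordinates. Tuples are put into $A$ only if $\sigma\cat i\in S$, and then according to the following rules, where again $k=|\sigma|$:
\begin{itemize}
\item $(\sigma\cat i,\rho)\in A$ if there is $p\subset\Gamma$ such that no $(\nu,q)\in U_k$ satisfies both $\nu\in D(\sigma\cat i,\rho)$ and $q\supseteq p$;
\item $(\sigma\cat i,\rho,\nu)\in A$ if some pair $(\nu',q)\in U_k$ satisfies both $\nu'\in D(\sigma\cat i,\rho)$ and $q\subset\Gamma$, and the first such pair to be enumerated has $\nu'=\nu$.
\end{itemize}
We call these the \emph{negative} and the \emph{positive} case. Both conditions are r.e.\ in $Y'$. They exclude each other, because $U_k$ is closed under extension. We may therefore define a partial $Y'$-recursive function by $F(\varnothing)=\varnothing$ and
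\[F(\sigma\cat i)=\begin{cases}
F(\sigma)\cat\langle0,i,m\rangle&\text{if $m$ is the witness for $(\sigma\cat i,F(\sigma))$,}\\
\nu\cat\langle1,|\sigma|,m\rangle&\text{if $m$ is the witness for $(\sigma\cat i,F(\sigma),\nu)$.}
\end{cases}\]
Witnesses are always plausible. Hence, if $F(\sigma)$ is defined, a downward induction on $l\leq|\sigma|$ shows that $F(\sigma)\in T(\sigma\res l,F(\sigma\res l))$. So $F$ is a tree map from $S$ to $T$.

Suppose $\Gamma$ is generic over $Y$ and $\sigma\cat i\in S$. Applying genericity to the $Y$-r.e.\ set
\[\{q:\exists\nu\in D(\sigma\cat i,\rho)\ (\nu,q)\in U_k\},\]
we see that one of the two cases holds. This proves \eqref{One2}.

Now let $\Gamma$ be arbitrary again, and let $y\in[T]$. Say that $y$ \emph{follows} $\sigma$ if $\rho=F(\sigma)$ is defined, $\rho\subset y$, and every initial segment of $y$ extending $\rho$ lies in $T(\sigma,\rho)$. Then $y$ follows $\varnothing$. Suppose it follows $\sigma$, and let $k=|\sigma|$ and $y(|\rho|)=\langle0,i,m\rangle$. There are two possibilities.

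If $y$ has no entry $\langle1,k,m'\rangle$ after $\rho$, then all its initial segments longer than $\rho$ lie in $D(\sigma\cat i,\rho)$. Thus $m$ is the witness for $(\sigma\cat i,\rho)$, and $y$ follows $\sigma\cat i$. Otherwise, let $\nu\cat\langle1,k,m'\rangle\subset y$ end with the first such entry. All initial segments of $y$ extending this string lie in $R(\sigma\cat i,\rho)$, necessarily by virtue of $\nu$ and $m'$. Thus $m'$ is the witness for $(\sigma\cat i,\rho,\nu)$, and again $y$ follows $\sigma\cat i$.

We conclude that $y=F(f)$ for some $f\in[S]$. Since $f(k)$ can be read off from the entry of $y$ at position $|F(f\res k)|$, the oracle $y\oplus Y'$ uniformly computes $f$, as well as the case which holds at each step. In particular, $(T,F)$ is a $Y'$-copy of $S$.

Finally, every $(y\oplus Y)$-r.e.\ set of binary strings closed under extension is, uniformly, of the form
\[V_k=\{q:\exists n\ (y\res n,q)\in U_k\}.\]
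If the positive case holds at step $k$, then an initial segment of $\Gamma$ lies in $V_k$. If the negative case holds, then all long initial segments of $y$ lie in the relevant set $D(\sigma\cat i,\rho)$, so some $p\subset\Gamma$ has no extension in $V_k$. Hence $\Gamma$ is generic over $y\oplus Y$. Given $n$, one can compute a $k$ such that $V_k=2^{<\omega}$ if $n\in(y\oplus Y)'$ and $V_k=\varnothing$ otherwise. Then $n\in(y\oplus Y)'$ exactly when the positive case holds at step $k$. This proves \eqref{One1}.
\end{proof}

\begin{proposition}\label{PropTower}
Let $a\leq b$ be wellfounded, let $S$ be an $X^{(b)}$-r.e.\ tree, and let $\Gamma_d\in2^\omega$ be uniformly recursive in $X^{(d+1)}$ for $a\leq d<b$. One can uniformly find an $X^{(b)}$-copy $(T,F)$ of $S$ such that $T$ is r.e.\ in $X^{(a)}$ and
\begin{enumerate}
\item\label{Tow1} whenever $y\in[T]$ and $a\leq d<b$, $\Gamma_d$ is generic over $y\oplus X^{(d)}$, and $(y\oplus X^{(d)})'\leq_T y\oplus X^{(d+1)}$ uniformly;
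\item\label{Tow2} if $\Gamma_d$ is generic over $X^{(d)}$ whenever $a\leq d<b$, then the copy is full.
\end{enumerate}
\end{proposition}
\begin{proof}
We use effective transfinite recursion on $b$. If $b=a$, let $T=S$ and let $F$ be the identity.

Suppose $b=c+1>a$. Lemma \ref{LemOneStep}, with $Y=X^{(c)}$ and $\Gamma=\Gamma_c$, gives a copy $(T_1,F_1)$ of $S$. The induction hypothesis gives an $X^{(c)}$-copy $(T,F_0)$ of $T_1$. Let $F=F_0\circ F_1$. Each $y\in[T]$ is $F_0(y_1)$ for some $y_1\in[T_1]$, and $y\oplus X^{(c)}\equiv_T y_1\oplus X^{(c)}$ uniformly. This yields \eqref{Tow1} for $d=c$, and the remaining claims are immediate.

Suppose $b>a$ is a limit. Compute a sequence $a=b_0<b_1<\cdots$ cofinal in $b$, and slow down the enumeration of $S$ so that its stages up to $n$ are recursive in $X^{(b_n)}$. Let $U$ be the tree of all strings of pairs
\[s=\big((\sigma(0),n_0),\dots,(\sigma(l-1),n_{l-1})\big)\]
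such that, for each $k<l$ with $n_k<l$, the string $\sigma\res(k+1)$ enters $S$ exactly at stage $n_k$. Whether $s\cat i\in U$ is decided uniformly by $X^{(b_{|s|})}$. For $\sigma\in S$, let $K(\sigma)\in U$ be the result of attaching the true stages to $\sigma$. Then $(U,K)$ is a full $X^{(b)}$-copy of $S$.

By the recursion theorem, there are trees $T_s$, uniformly r.e.\ in $X^{(b_{|s|})}$, such that
\[T_s=\{\varnothing\}\cup\{i\cat\tau: s\cat i\in U\text{ and }\tau\in T^*_{s\cat i}\},\]
where $(T^*_{s\cat i},E_{s\cat i})$ is the copy of $T_{s\cat i}$ which the induction hypothesis provides for the pair $b_{|s|}<b_{|s|+1}$. For $s\cat t\in U$, define $F_s(t)$ by recursion on $|t|$:
\[F_s(\varnothing)=\varnothing,\qquad F_s(i\cat t)\simeq i\cat E_{s\cat i}(F_{s\cat i}(t)).\]
Each $F_s$ is a partial $X^{(b)}$-recursive tree map into $T_s$. Put $T=T_\varnothing$ and $F=F_\varnothing\circ K$. Under the hypothesis of \eqref{Tow2}, every $E_{s\cat i}$ has domain $T_{s\cat i}$. Induction on $|t|$ then shows that $F_s(t)$ is defined whenever $s\cat t\in U$, so $\mathrm{dom}\,F=S$.

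Let $y\in[T]$. Beginning with $y_0=y$ and $s_0=\varnothing$, we obtain numbers $i_n$, strings $s_{n+1}=s_n\cat i_n\in U$, and paths $y_n\in[T_{s_n}]$ such that
\[y_n=i_n\cat y_n^*,\qquad y_n^*=E_{s_{n+1}}(y_{n+1})\in[T^*_{s_{n+1}}].\]
Both $s_{n+1}$ and $y_n^*$ are uniformly recursive in $y\oplus X^{(b_n)}$. Conversely, $y$ is uniformly recursive in $y_n^*\oplus X^{(b_n)}$, given $s_{n+1}$. Therefore, for $b_n\leq d<b_{n+1}$, property \eqref{Tow1} passes from $y_n^*$ to $y$.

Lastly, induction on $l$ shows that $F_{s_n}(i_n,\dots,i_{n+l-1})$ is defined and is an initial segment of $y_n$, for all $n$. Hence $y=F_\varnothing(i_0,i_1,\dots)$. The path $(i_0,i_1,\dots)\in[U]$ is uniformly recursive in $y\oplus X^{(b)}$, so $(T,F)$ is an $X^{(b)}$-copy of $S$.
\end{proof}

The reals whose genericity we wish to preserve are the following.

\begin{definition}
For wellfounded $d\in\Lambda$, let $G_d=\Gen(\varnothing^{(d)})$. A real $X$ is \emph{$b$-tame} if $G_d$ is generic over $X^{(d)}$ for all $d<b$.
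\end{definition}

\begin{corollary}\label{CorCert}
There is an arithmetical relation ``$y$ is an $(a,b,\psi)$-certificate for $X$'' with the following properties. Suppose $b\leq a$ are wellfounded and $\psi$ is an arithmetical formula with one free set variable.
\begin{enumerate}
\item\label{Cert1} If $X$ is $b$-tame and $\psi(X^{(a)})$ holds, then $X$ has an $(a,b,\psi)$-certificate.
\item\label{Cert2} If $y$ is an $(a,b,\psi)$-certificate for $X$, then $\psi(X^{(a)})$ holds, $y$ is arithmetical in $X^{(a)}$, $X\oplus y$ is $b$-tame, and
\[(X\oplus y)^{(d)}\equiv_T y\oplus X^{(d)}\quad\text{for all }d\leq a.\]
\end{enumerate}
\end{corollary}
\begin{proof}
Say $\psi$ is $\Sigma^0_n$, and let $c=a+n$. The tree
\[S=\{0^l: l=0\text{ or }\psi(X^{(a)})\}\]
is uniformly r.e.\ in $X^{(c)}$. Let $\Gamma_d=G_d$ for $d<b$, and $\Gamma_d=\Gen(X^{(d)})$ for $b\leq d<c$. Apply the procedure of Proposition \ref{PropTower} to these indices and to the pair $0\leq c$. Declare $y$ to be a certificate if the procedure returns an index and $y$ is a path through the $X$-r.e.\ tree $T$ with that index. This relation is arithmetical, and it makes sense whether or not $a$ is wellfounded.

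Under the hypotheses of \eqref{Cert1}, the copy is full and $0^\omega\in[S]$, so $F(0^\omega)$ is a certificate. Conversely, if $y\in[T]$, then $S$ has a path. Thus $\psi(X^{(a)})$ holds and $y=F(0^\omega)\leq_T X^{(c)}$. The last two assertions of \eqref{Cert2} follow from Proposition \ref{PropTower}\eqref{Tow1} and Lemma \ref{LemIterate}.
\end{proof}

\begin{remark}\label{RemAbs}
Being a certificate is absolute between $\omega$-models. Thus, if one model produces a certificate $y$ for $X$, then \eqref{Cert2} holds in \emph{every} $\omega$-model of $\zfcm$ which contains $X$ and $y$ and regards $a$ as wellfounded. Each model interprets it with its own version of $X^{(a)}$.
\end{remark}

\section{A Chain Below $\KO$}\label{SectChain}
Apply Lemma \ref{LemModels} to $\varnothing$ to obtain a model $M$ and a hyperlow $z\leq_T\KO$ which is an upper bound of its reals. Working outside of $M$, choose two sequences in $H$ which approach the standard cut from opposite sides:
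\begin{itemize}
\item $\beta_0<\beta_1<\cdots$, cofinal in $W$;
\item $e_0>e_1>\cdots$, coinitial in $H\setminus W$, such that $e_0$ is wellfounded in $M$ and each interval $E_j=\{e:e_{j+1}<e\leq e_j\}$ is infinite.
\end{itemize}
Since $M$ regards $E_j$ as wellordered, it has a least element, which we denote by $e_{j+1}+1$. Put
\[a_j=\omega^{e_j}+1,\qquad b_j=\omega^{e_{j+1}+1}.\]
Thus $a_{j+1}<b_j<a_j$, and $\omega^{e_{j+1}}\cdot n<b_j$ for all $n\in\omega$.

We view each $G_d$ as a function on $H\times\omega$. Write $G_d^\beta$ for its $\beta$th column, and $G_d^{>\beta}$ and $G_d^{\geq\beta}$ for its restrictions to the columns indicated.

\begin{definition}
Given a real $x$, an element $\beta\in H$, and a wellfounded $e\in H$, let $u(x,\beta,e)$ be the result of adding $x^{(\omega^e)}$, modulo $2$, to the $\beta$th column of $G_{\omega^e}^{\geq\beta}$.
\end{definition}

Thus $u(x,\beta,e)$ computes $G_{\omega^e}^{>\beta}$ outright, and it computes $x^{(\omega^e)}$ when joined with $G_{\omega^e}^\beta$. The same is true of its finite variants.

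We define reals $x_j\in M$ so that
\[M\models\text{``$x_j$ is $a_j$-tame.''}\]
Let $x_0=\varnothing$. Suppose $x_j$ is given, and work in $M$. For $e\in E_j$, put $u_e=u(x_j,\beta_j,e)$. By tameness and (G2), $u_e$ is generic over $x_j^{(\omega^e)}$. The latter computes $x_j^{(b_j)}$, as well as $u_{e'}$ for each $e'<e$ in $E_j$. By (G2) and (G3), every finite join of distinct $u_e$ is therefore generic over $x_j^{(b_j)}$.

The sequence of the $u_e$ and the jump of $x_j^{(b_j)}$ are both recursive in $x_j^{(a_j)}$. Hence Lemma \ref{LemVariants} yields a real $w_j=\bigoplus_{e\in E_j}w_{j,e}$ and a number $k_j$ such that
\begin{enumerate}
\item[(A$_j$)] $w_j$ is computed from $x_j^{(a_j)}$ by the $k_j$th Turing reduction;
\item[(B$_j$)] $w_{j,e}=^*u(x_j,\beta_j,e)$ for all $e\in E_j$;
\item[(C$_j$)] $w_j$ is generic over $x_j^{(b_j)}$.
\end{enumerate}

Let $X_j=x_j\oplus w_j$. We claim that $X_j$ is $b_j$-tame. If $d<b_j$, then $G_d$ is generic over $x_j^{(d)}$, and (C$_j$) implies that $w_j$ is generic over $x_j^{(d)}\oplus G_d$. Using (G3) in both directions, we see that $G_d$ is generic over $x_j^{(d)}\oplus w_j$. By \eqref{EqGeneric}, this real is Turing equivalent to $X_j^{(d)}$, as required.

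All reals mentioned in (A$_j$)--(C$_j$) are obtained from $X_j^{(a_j)}$ by uniform reductions. Substituting these reductions, we obtain an arithmetical formula $\psi_j$ such that $\psi_j(X_j^{(a_j)})$ expresses the conjunction of (A$_j$)--(C$_j$). It does so in every $\omega$-model of $\zfcm$ which contains $X_j$ and regards $e_j$ as wellfounded.

By Corollary \ref{CorCert}\eqref{Cert1} within $M$, there is an $(a_j,b_j,\psi_j)$-certificate $y_j\in M$ for $X_j$. We set
\[x_{j+1}=X_j\oplus y_j.\]
By Corollary \ref{CorCert}\eqref{Cert2}, $x_{j+1}$ is $b_j$-tame in $M$, and so it is $a_{j+1}$-tame there. This completes the construction.

Let $I=\{x_j:j\in\omega\}$. Since $I\subseteq M$, the real $z$ is an upper bound of $I$.

\section{Upper Bounds}\label{SectBounds}
For the next three lemmas, fix a hyperlow upper bound $g$ of $I$, and let $N$ be obtained by applying Lemma \ref{LemModels} to $g$. Then $I\subseteq N$. Since the $e_j$ are coinitial in $H\setminus W$, there is $j_0$ such that $e_{j_0}$ is wellfounded in $N$.

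\emph{From now on, all iterated jumps and all reals $G_d$ are computed in $N$.} By Remark \ref{RemAbs}, for every $j\geq j_0$ the statements (A$_j$)--(C$_j$) hold with this interpretation, $y_j$ is arithmetical in $X_j^{(a_j)}$, and $x_{j+1}^{(b_j)}\equiv_T y_j\oplus X_j^{(b_j)}$. Combining the last fact with (C$_j$) and \eqref{EqGeneric}, we obtain
\begin{equation}\label{EqLow}
x_{j+1}^{(b_j)}\equiv_T x_{j+1}\oplus x_j^{(b_j)}\qquad\text{for }j\geq j_0.
\end{equation}

We first find some upper bounds in $N$.

\begin{lemma}\label{LemBound}
For each $j\geq j_0$, the real $v_j=x_j^{(\omega^{e_j}\cdot4)}$ computes every element of $I$.
\end{lemma}
\proof
Let $j\geq j_0$. By (A$_j$), $X_j\leq_T x_j^{(a_j)}$. Moreover, $y_j\leq_T X_j^{(a_j+n)}$ for some $n\in\omega$. Since $a_j+a_j+n<\omega^{e_j}\cdot3$, we have
\[x_{j+1}\leq_T x_j^{(\omega^{e_j}\cdot3)}.\]
Since $\omega^{e_{j+1}}\cdot4<\omega^{e_j}$, it follows that $v_{j+1}\leq_T v_j$. Hence $x_k\leq_T v_k\leq_T v_j$ for $k\geq j$, while $x_k\leq_T x_j\leq_T v_j$ for $k<j$.
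\endproof

The chain supplies $G_{\omega^e}^{>\beta_j}$ for $e\in E_j$, so it supplies fewer and fewer columns as $e$ descends towards the standard cut. The next lemma says that a hyperlow upper bound cannot be so sparing. It is here that we use the argument by least witnesses described in the introduction.

\begin{lemma}\label{LemOverspill}
There is $\beta^*\in W$ such that $G_{\omega^e}^{>\beta^*}\leq_h g$ for all $e\leq e_{j_0}$.
\end{lemma}
\begin{proof}
For $e,\beta\leq e_{j_0}$, consider the statement
\[G_{\omega^e}^{>\beta}\leq_T g^{(\omega^\beta)}.\]
We claim that for each $e\leq e_{j_0}$ it holds for some standard $\beta$. If $e$ is standard, this is because $G_{\omega^e}$ is hyperarithmetic. If $e$ is nonstandard, then $e\in E_j$ for some $j\geq j_0$, and (B$_j$) gives
\[G_{\omega^e}^{>\beta_j}\leq_T w_j\leq_h g.\]
By (H1), the statement then holds for every sufficiently large standard $\beta\geq\beta_j$.

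Within $N$, let $\beta(e)$ be the least $\beta$ for which the statement holds. The set $\{\beta(e):e\leq e_{j_0}\}$ belongs to $N$ and, by the claim, is a subset of $W$. By Lemma \ref{LemModels}\eqref{Mod3}, it has a bound $\beta^*\in W$. Hence $G_{\omega^e}^{>\beta^*}\leq_T g^{(\omega^{\beta^*})}$ for all $e\leq e_{j_0}$. The real on the right is computed correctly by $N$, so it is hyperarithmetic in $g$.
\end{proof}

\begin{lemma}\label{LemUnlock}
For all sufficiently large $j$, we have $x_{j+1}^{(b_j)}\leq_h g$.
\end{lemma}
\begin{proof}
Let $j\geq j_0$ be such that $\beta_j>\beta^*$. Let $e$ be the least element of $E_j$, so that $\omega^e=b_j$. By Lemma \ref{LemOverspill}, the column $G_{b_j}^{\beta_j}$ is hyperarithmetic in $g$. So is $w_{j,e}$, as it is recursive in $x_{j+1}$. By (B$_j$), adding $G_{b_j}^{\beta_j}$ to the $\beta_j$th column of $w_{j,e}$ yields a finite variant of $x_j^{(b_j)}$. Hence $x_j^{(b_j)}\leq_h g$, and the lemma follows from \eqref{EqLow}.
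\end{proof}

We can now prove the theorems stated in the introduction.

\begin{proof}[Proof of Theorem \ref{ThmStrong}]
Let $g$ be an upper bound of $I$. Suppose first that $g$ is hyperlow. Choose $N$ and $j_0$ as above and $j\geq j_0$ as in Lemma \ref{LemUnlock}, and put
\[v=v_{j+1},\qquad h=x_{j+1}^{(b_j)}.\]
Then $v$ is an upper bound of $I$ by Lemma \ref{LemBound}, and $h\leq_h g$. Since $e_{j+1}$ is nonstandard, every standard $a\in\Lambda$ is smaller than $\omega^{e_{j+1}}$. For such $a$, therefore,
\[v^{(a)}\equiv_T x_{j+1}^{(\omega^{e_{j+1}}\cdot4+a)}\leq_T x_{j+1}^{(\omega^{e_{j+1}}\cdot5)}\leq_T h.\]
The jumps $v^{(a)}$ are computed correctly by $N$, and $v$ is hyperlow because $v\leq_h g$. By (H1), every real hyperarithmetic in $v$ is recursive in $h$.

If $g$ is not hyperlow, then $z\leq_h\KO\leq_h g$ by (H2). Since $z$ is a hyperlow upper bound of $I$, the first case applies to it, and the resulting $v$ and $h$ also serve for $g$.
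\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
Let $g$ be an upper bound of $I$, and let $v$ and $h$ be as in Theorem \ref{ThmStrong}. Then $v\leq_h g$. If also $g\leq_h v$, then $h'$ would be hyperarithmetic in $v$ and thus recursive in $h$, which is impossible. So $I$ has no minimal upper bound.

In particular, $I$ has no element of greatest hyperdegree. It thus has a $<_h$-increasing subsequence, and this has the same upper bounds as $I$. Finally, $x_j\leq_h z<_h\KO$ for all $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmRel}]
Relativize the preceding argument to $x$. That is, take $H$ to be $x$-recursive with wellfounded part of length $\omega_1^x$, give every computation $x$ as an additional oracle, and let $x_0=x$. Every upper bound $g$ now satisfies $x\leq_h g$. For such reals, (H1) and (H2) hold with $\omega_1^x$ and $\KO^x$ in place of $\ck$ and $\KO$, so the proofs are unchanged. The sequence lies between $x$ and a real $z$ with $\omega_1^z=\omega_1^x$, whence $\omega_1^{x_n}=\omega_1^x$ for all $n$.
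\end{proof}

\section{Concluding Remarks}
By a theorem of Sacks \cite{Sa76}, every countable admissible ordinal greater than $\omega$ is of the form $\omega_1^x$. Theorem \ref{ThmRel} therefore yields:

\begin{corollary}
For every countable admissible $\alpha>\omega$, there is a $<_h$-increasing sequence of reals $x_n$, with $\omega_1^{x_n}=\alpha$ for all $n$, which has no minimal upper bound.
\end{corollary}

Theorem \ref{ThmMain} shows that Sacks' existence theorem for minimal upper bounds needs some closure hypothesis. We have not determined the weakest one that suffices. In particular, our argument does not decide whether the hyperdegrees in an arbitrary countable admissible set, such as the one in \cite{Ab79}, have a minimal upper bound.

\begin{thebibliography}{99}

\bibitem{Ab79}
F.~G. Abramson.
\newblock Sacks Forcing Does Not Always Produce a Minimal Upper Bound.
\newblock {\em Adv. Math.}, 31:110--130, 1979.

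\bibitem{Ag19}
J.~P. Aguilera.
\newblock The Order of Reflection.
\newblock arXiv:1906.11769, 2019.

\bibitem{ChYu15}
C.~T. Chong and L.~Yu.
\newblock {\em Recursion Theory: Computational Aspects of Definability}.
\newblock De Gruyter, Berlin, 2015.

\bibitem{GaSa67}
R.~O. Gandy and G.~E. Sacks.
\newblock A Minimal Hyperdegree.
\newblock {\em Fund. Math.}, 61:215--223, 1967.

\bibitem{Ge10}
P.~M. Gerdes.
\newblock Harrington's Solution to McLaughlin's Conjecture and Non-uniform Self-moduli.
\newblock Preprint, 2010.

\bibitem{Ham16}
J.~D. Hamkins.
\newblock Upward Closure and Amalgamation in the Generic Multiverse of a Countable Model of Set Theory.
\newblock {\em RIMS K\^oky\^uroku}, 2016.

\bibitem{Ha76}
L.~Harrington.
\newblock McLaughlin's Conjecture.
\newblock Handwritten notes, 1976.

\bibitem{Ha68}
J.~Harrison.
\newblock Recursive Pseudo-Well-Orderings.
\newblock {\em Trans. Amer. Math. Soc.}, 131:526--543, 1968.

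\bibitem{Ro71}
R.~W. Robinson.
\newblock Interpolation and Embedding in the Recursively Enumerable Degrees.
\newblock {\em Ann. of Math.}, 93:285--314, 1971.

\bibitem{Sa63}
G.~E. Sacks.
\newblock {\em Degrees of Unsolvability}.
\newblock Annals of Mathematics Studies 55. Princeton University Press, 1963.

\bibitem{Sa76}
G.~E. Sacks.
\newblock Countable Admissible Ordinals and Hyperdegrees.
\newblock {\em Adv. Math.}, 20:213--262, 1976.

\bibitem{Sa90}
G.~E. Sacks.
\newblock {\em Higher Recursion Theory}.
\newblock Perspectives in Mathematical Logic. Springer-Verlag, Berlin, 1990.

\bibitem{Si16}
S.~G. Simpson.
\newblock Implicit Definability in Arithmetic.
\newblock {\em Notre Dame J. Formal Logic}, 57:329--339, 2016.

\bibitem{Yu06}
L.~Yu.
\newblock Lowness for Genericity.
\newblock {\em Arch. Math. Logic}, 45:233--238, 2006.

\end{thebibliography}
\end{document}
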